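\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\OO{{\mathbb O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{Area-minimizing Hypercones of Large Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{49Q05, 49Q20, 53A10, 53C38}

\keywords{Area-minimizing hypercone, density, calibration, isoparametric hypersurface, singular ambient space.}

\begin{abstract}
We prove that the largest density of an area-minimizing hypercone in $\RR^{n+1}$ lies between $\sqrt n/5$ and $2\sqrt n$. So the elementary upper bound has the right order, although the classical isoparametric examples have uniformly bounded density. Our cones come from least-area hypersurfaces in lens spaces. We also give area-minimizing hypercones whose cross sections are smooth but not isoparametric, and one whose singular set is a union of three orthogonal subspaces.
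\end{abstract}

\maketitle

\section{Introduction}

Singularities of area-minimizing hypersurfaces are modeled on area-minimizing hypercones in $\RR^{n+1}$. These cones are flat for $n\le 6$ (see \cite{Simons}), and the first singular one was shown to be minimizing by Bombieri, De Giorgi and Giusti \cite{BDG}. Further examples were found in \cite{Lawson}, \cite{FK}, \cite{Lawlor} (see also \cite{TZ}). All the examples that we know of are cones over isoparametric hypersurfaces of spheres, or products of such cones with Euclidean spaces. Much more is available for stable hypercones (see \cite{HS}), in higher codimension (see \cite{KL}), or for stable hypersurfaces in a perturbed ambient metric (see \cite{Simon}).

The first invariant of a cone is its density at the vertex. Ilmanen and White \cite{IW} found the best dimension-free lower bound, $\sqrt2$, for topologically nontrivial minimizing hypercones with an isolated singularity. In the other direction, comparison with the unit sphere gives an upper bound of order $\sqrt n$. But by M\"unzner's theorem \cite{Munzner}, a minimal isoparametric hypercone is algebraic of degree at most $6$, so its density is at most $6$ in every dimension. This leaves two basic problems. Are there area-minimizing hypercones which do not come from isoparametric hypersurfaces? And how large can the density be? In this paper, we answer the first and determine the order of growth in the second.

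We begin with an example in a singular ambient space. Let $S^n(\rho)$ be the round sphere of radius $\rho\le1$. Morgan \cite{Morgan} showed that the cone over its equator is area-minimizing in $C(S^n(\rho))$ exactly when
\begin{equation}\label{morgan}
n\rho\ge 2\sqrt{n-1}.
\end{equation}
Wang \cite{Wang} built a regularity theory in singular ambient manifolds on the competition behind this inequality. Pushing a cone off the vertex saves area in the cross sections and costs area in the radial direction. Wang showed that the saving wins for $n=2$ in nonflat cones of nonnegative scalar curvature. Wang also derived \eqref{morgan}, for $n\le 6$, from an equation for an angle by which the normal is tilted towards the radial direction.

We will use the same competition when $n$ is large. The radial cost is then of order $n^2$, so it can outweigh a very unstable cross section. We apply this in the flat singular spaces $\CC^m/\ZZ_k$, with $k$ comparable to $m$. The following is our main result:

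\begin{theorem}\label{main1}
For $n\ge2$, let $\Theta^*(n)$ be the supremum of the densities of area-minimizing hypercones of multiplicity one in $\RR^{n+1}$. Then
$$\tfrac15\sqrt n\le \Theta^*(n)\le 2\sqrt n.$$
More precisely, let $n+1=2m$ and let $k$ be an integer with $1\le k\le n/5$. Then there is an area-minimizing hypercone $C_k\subseteq\CC^m$ such that:
\begin{enumerate}
\item multiplication by $e^{i\pi/k}$ preserves $C_k$ and exchanges its two sides;
\item its density satisfies $\frac12\sqrt k\le\Theta(C_k)\le\frac65\sqrt k$;
\item no nonzero real polynomial of degree less than $k$ vanishes on $C_k$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (3), for $k\ge7$ the cone $C_k$ is neither isoparametric nor a cylinder over an isoparametric cone. The range of $k$ is optimal up to a constant factor, since no minimizing hypercone satisfies (1) with $k>4n$ (see Remark \ref{range}). We do not know whether the cross section of $C_k$ is smooth.
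\end{remark}

Theorem \ref{main1} comes from a criterion for a minimizing hypersurface to pass through the vertex of a general cone. If $\tau$ is an isometry of $Y$, we call a set $E\subseteq Y$ \emph{odd} when $\tau(E)=Y\setminus E$ up to a null set.

\begin{theorem}\label{main2}
Let $Y^n$, $n\geq 2$, be a closed Riemannian manifold with an isometric involution $\tau$. Suppose there is a smooth map $\Phi:Y\to\RR^l$ such that
$$|\Phi|=1,\qquad \Phi\circ\tau=-\Phi,\qquad |d\Phi|^2:=\sum_{j=1}^l|\nabla\Phi_j|^2\le \frac{n^2}{4}.$$
Then there is an odd set of least perimeter, and for every such set $E$ the cone $C(E)$ is minimizing in $C(Y)$. The same holds for the cone over the preimage of $E$ in any finite Riemannian cover of $Y$.
\end{theorem}

The constant $1/4$ is the best one valid in all dimensions (see Remark \ref{sharp}). The closest earlier result is Lawlor's curvature criterion \cite{Lawlor}, which requires bounds for the second fundamental form and the normal injectivity radius of the cross section. In comparison, Theorem \ref{main2} needs no information about the shape of $\partial E$, which may be singular.

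Since the cones $C_k$ are not explicit, we add two examples whose singular sets can be identified. The first answers the isoparametric question among cones with an isolated singularity.

\begin{example}\label{ex1}
For all sufficiently large $m$, there is an area-minimizing hypercone in $\RR^{3m}$ whose cross section is a smooth embedded $S^1\times S^{m-1}\times S^{m-1}\times S^{m-1}$ with nonconstant principal curvatures.
\end{example}

The second shows that the singular set of an area-minimizing hypersurface in Euclidean space need not be a manifold. It is one of the minimal cubic cones of Tkachev \cite{Tkachev}; we are not aware of an earlier proof that it minimizes area.

\begin{example}\label{ex2}
Let $\OO$ denote the octonions. The cone
$$\{(u,v,z)\in\OO^3=\RR^{24}\mid \langle zu,v\rangle=0\}$$
is area-minimizing. Its singular set is the union of the three coordinate copies of $\OO$. In particular, it has non-isolated singularities and is not a cylinder.
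\end{example}

Let us outline the proofs. An odd set of least perimeter is minimizing, without any constraint, in each region $\{\pm\Phi_j>0\}$. By duality it has a calibration there (Section 2). We average these calibrations with the weights $\Phi_j^2$. The average $X$ is no longer divergence free. However, it is shorter than a unit vector wherever the calibrations disagree, and this gives
$$(\dv X)^2\le4|d\Phi|^2(1-|X|^2).$$
This inequality is the main new step. It is a nonlinear analogue of the IMS localization formula for Schr\"odinger operators (see \cite{CFKS}). The unused length is then spent on tilting $X$ towards the radial direction, as in \cite[Section 5]{Wang}, and we obtain a calibration of the cone (Section 3). For lens spaces we take $\Phi$ to be the Veronese map, and we bound the density from below by Ledoux's heat flow argument \cite{Ledoux} (Section 4). The two examples are also proved by radial tilting (Section 5).

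\section{Preliminaries}

Here we fix notation and prove two lemmas on calibrations. We refer to \cite{Giusti} for sets of finite perimeter.

\subsection{Minimizing Boundaries and Cones}
For a set $E$ of locally finite perimeter, let $\mu_E=|D\chi_E|$, $P(E;U)=\mu_E(U)$, and let $P(E)$ be the total perimeter. We say that $E$ is \emph{minimizing} in an open set $U$ if $P(E;V)\le P(F;V)$ whenever $V$ is open and $E\triangle F\subset\subset V\subset\subset U$.

For a closed manifold $(Y^n,g)$, let $C(Y)$ be the cone with metric $dr^2+r^2g$ and vertex $O$. Perimeters are computed in $C(Y)\setminus\{O\}$, and the set $V$ above may contain $O$. If $E\subseteq Y$ has finite perimeter, then
$$d\mu_{C(E)}=r^{n-1}dr\,d\mu_E .$$
An area-minimizing hypercone of multiplicity one is a nonempty set $C=\spt\mu_{C(E)}$, where $E\subseteq S^n$ and $C(E)$ is minimizing in $C(S^n)=\RR^{n+1}$.

\subsection{Densities}
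The density of such a hypercone is
$$\Theta(C)=\frac{P(C(E);B_1)}{\omega_n}=\frac{P(E)}{|S^{n-1}|},$$
where $\omega_n=|S^{n-1}|/n$. The integrals $I_j=\int_0^\pi\sin^j\theta\,d\theta$ decrease in $j$ and satisfy $I_{j-1}I_j=2\pi/j$. Since $|S^n|=I_{n-1}|S^{n-1}|$, we have
\begin{equation}\label{wallis}
\sqrt{\frac{2\pi}{n}}\le\frac{|S^n|}{|S^{n-1}|}\le\sqrt{\frac{2\pi}{n-1}}.
\end{equation}
Comparing $C(E)$ with $C(E)\cup B_1$ and $C(E)\setminus B_1$ gives $P(C(E);B_1)\le\frac12|S^n|$. For $n\ge2$ this yields the classical bound
\begin{equation}\label{upper}
\Theta(C)\le\frac n2\sqrt{\frac{2\pi}{n-1}}\le2\sqrt n.
\end{equation}

\subsection{Calibrations}
\begin{definition}
Let $Z$ be a measurable vector field with $|Z|\le1$ whose distributional divergence is a locally bounded function. We say that $Z$ is \emph{adapted} to $E$ in an open set $U$ if
$$\int_E\big(Z\cdot\nabla\psi+\psi\dv Z\big)=\int\psi\,d\mu_E,\qquad\forall\psi\in C^1_c(U).$$
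\end{definition}

This condition is local. It holds if $Z$ and $\partial E$ are $C^1$ and $Z$ is the outer unit normal along $\partial E$. The next lemma is the usual subcalibration argument (see \cite{DP}).

\begin{lemma}\label{sub}
Let $M=C(Y)$ and $S=\{O\}$, or let $M$ be a Euclidean space and $S$ a finite union of subspaces of codimension at least $2$. Let $E$ have locally finite perimeter in $M$. Suppose $Z$ is adapted to $E$ in $M\setminus S$, with $\dv Z\le0$ in $E$ and $\dv Z\ge0$ outside $E$. Then $E$ is minimizing in $M$.
\end{lemma}

\begin{proof}
Let $E\triangle F\subset\subset V\subset\subset M$ and $0\le\psi\in C_c^1(M\setminus S)$. Approximating $\chi_F$ by smooth functions and integrating by parts, we get $\int_F\dv(\psi Z)\le\int\psi\,d\mu_F$. The sign condition gives $\int_E\psi\dv Z\le\int_F\psi\dv Z$. Hence
$$\int\psi\,d\mu_E\le\int\psi\,d\mu_F+\int_{E\triangle F}|\nabla\psi|.$$
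Take $\psi=\psi_0\beta_\epsilon$. Here $\psi_0\geq 0$ has compact support and equals $1$ on $V$, while $\beta_\epsilon$ vanishes near $S$, equals $1$ at distance at least $\epsilon$ from $S$, and satisfies $0\le\beta_\epsilon\le1$, $|\nabla\beta_\epsilon|\le C/\epsilon$. Then $\int_V|\nabla\beta_\epsilon|\to0$. Since $\mu_E(S)=0$, letting $\epsilon\to0$ gives $\int\psi_0\,d\mu_E\le\int\psi_0\,d\mu_F$. The two measures agree outside $V$, so $P(E;V)\le P(F;V)$.
\end{proof}

Conversely, minimizing boundaries are calibrated. This duality goes back to Federer \cite{Federer}. We include a proof of the form we need.

\begin{lemma}\label{dual}
Let $U$ be open in a closed manifold $Y$, and let $E$ be a set of finite perimeter which is minimizing in $U$. Then there is a vector field $X$ on $U$, adapted to $E$ in $U$, with $\dv X=0$.
\end{lemma}

\begin{proof}
Let $v,\psi\in C^1_c(U)$ and $u=\chi_E+t(v+\psi\chi_E)$. For $0<s<1$, the set $\{u>s\}$ agrees with $E$ outside a compact subset of $U$. By the coarea formula, $|Du|(U)\ge P(E;U)$. On the other hand,
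$$Du=(1+t\psi)D\chi_E+t(\nabla v+\chi_E\nabla\psi)\,d\mathrm{vol},$$
and the two terms are mutually singular. So for small $|t|$,
$$|Du|(U)=P(E;U)+t\int\psi\,d\mu_E+|t|\int_U|\nabla v+\chi_E\nabla\psi|.$$
Using both signs of $t$, we obtain
$$\Big|\int\psi\,d\mu_E\Big|\le\int_U|\nabla v+\chi_E\nabla\psi|.$$
Thus $\nabla v+\chi_E\nabla\psi\mapsto\int\psi\,d\mu_E$ is a well-defined linear functional of norm at most $1$ on a subspace of the $L^1$ vector fields on $U$. By the Hahn--Banach theorem there is a measurable $X$ with $|X|\le1$ and
$$\int_UX\cdot(\nabla v+\chi_E\nabla\psi)=\int\psi\,d\mu_E,\qquad\forall v,\psi\in C_c^1(U).$$
Setting $\psi=0$ shows that $\dv X=0$. Setting $v=0$ shows that $X$ is adapted.
\end{proof}

\section{The Case of a General Cone}

In this section we prove Theorem \ref{main2}. We first state the radial tilting argument without any symmetry assumption.

\begin{prop}\label{tilt}
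Let $E$ be a set of finite perimeter in a closed manifold $Y^n$. Suppose $X$ is adapted to $E$ in $Y$ and
\begin{equation}\label{key}
(\dv X)^2\le n^2(1-|X|^2)\quad\text{almost everywhere}.
\end{equation}
Then $C(E)$ is minimizing in $C(Y)$.
\end{prop}

\begin{proof}
Write $h=\dv X$. Extend $h$ and $X$ to be parallel along the rays of $C(Y)$, and put
$$Z=X-\frac hn\,\partial_r.$$
By \eqref{key}, $|Z|\le1$. Let $A\subseteq Y$ be measurable and $\psi\in C_c^1(C(Y)\setminus\{O\})$. Integrating by parts in $r$, we have
\begin{align*}
\int_{C(A)}Z\cdot\nabla\psi
&=\int_0^\infty\!\!\int_A\Big(\frac1rX\cdot\nabla^Y\psi-\frac hn\,\partial_r\psi\Big)r^n\,d\mathrm{vol}_Y\,dr\\
&=\int_0^\infty\!\!\int_A\big(X\cdot\nabla^Y\psi+h\psi\big)r^{n-1}\,d\mathrm{vol}_Y\,dr.
\end{align*}
For $A=Y$ the inner integral vanishes, so $\dv Z=0$. For $A=E$ the right-hand side equals $\int\psi\,d\mu_{C(E)}$, so $Z$ is adapted to $C(E)$. Now Lemma \ref{sub} applies.
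\end{proof}

\begin{remark}
On $S^n(\rho)$, let $\theta$ be the latitude, $e_\theta$ the corresponding unit vector field, and $X=\cos H(\theta)\,e_\theta$. The equation $\dv X=-n\sin H$, which gives equality in \eqref{key}, reads
$$H'=n\rho-(n-1)\tan\theta\cot H.$$
This is the equation studied in \cite[Section 5]{Wang}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main2}]
Denote by $\zeta_1,\dots,\zeta_{2l}$ the functions $\max\{\pm\Phi_j,0\}$, and let $U_a=\{\zeta_a>0\}$. Each $\zeta_a^2$ is $C^1$, and almost everywhere
\begin{equation}\label{partition}
\sum_a\zeta_a^2=1,\qquad\sum_a\zeta_a\nabla\zeta_a=0,\qquad\sum_a|\nabla\zeta_a|^2=|d\Phi|^2.
\end{equation}
We need two lemmas, whose proofs are given afterwards.

\begin{lemma}\label{odd}
There is an odd set of least perimeter. Any such set $E$ is minimizing in each $U_a$, and
$$P(E)\le\frac1{\sqrt{2\pi}}\int_Y|d\Phi|.$$
\end{lemma}

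\begin{lemma}\label{patch}
If a set $E$ of finite perimeter is minimizing in each $U_a$, then there is a vector field $X$ adapted to $E$ in $Y$ such that
$$(\dv X)^2\le4|d\Phi|^2(1-|X|^2)\quad\text{almost everywhere}.$$
\end{lemma}

Since $4|d\Phi|^2\le n^2$, these lemmas give an adapted field satisfying \eqref{key}. Proposition \ref{tilt} then shows that $C(E)$ is minimizing. Both adaptedness and \eqref{key} are local conditions. So they hold for the lifts of $X$ and $E$ to a finite Riemannian cover, and Proposition \ref{tilt} applies there as well.
\end{proof}

We now prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{odd}]
Let $b$ be a standard Gaussian vector in $\RR^l$ and $f_b=b\cdot\Phi$. At each point $y$, the value $f_b(y)$ is a standard Gaussian variable. It is independent of $\nabla f_b(y)$, because $\sum_j\Phi_j\nabla\Phi_j=0$. Also $\mathbb E|\nabla f_b|^2=|d\Phi|^2$. By Fubini's theorem $\{f_b=0\}$ is almost surely a null set, and then $\{f_b>0\}$ is odd.

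The functions $\min\{1,\max\{f_b,0\}/\epsilon\}$ converge in $L^1$ to the characteristic function of $\{f_b>0\}$. By lower semicontinuity, Fatou's lemma and independence,
$$\mathbb E\,P(\{f_b>0\})\le\liminf_{\epsilon\to0}\int_Y\frac{\mathbb P(0<f_b<\epsilon)}{\epsilon}\,\mathbb E|\nabla f_b|\le\frac1{\sqrt{2\pi}}\int_Y|d\Phi|.$$
So some odd set satisfies the stated bound. Oddness is preserved under $L^1$ convergence. Hence a minimizer $E$ exists by the compactness theorem for sets of finite perimeter.

Now let $U=U_a$ and $E\triangle F\subset\subset U$. Since $\Phi\circ\tau=-\Phi$, the sets $U$ and $\tau(U)$ are disjoint. Define $F'$ to be $F$ in $U$, the complement of $\tau(F)$ in $\tau(U)$, and $E$ elsewhere. Then $F'$ is odd and agrees with $E$ outside a compact subset of $U\cup\tau(U)$. Therefore
$$0\le P(F')-P(E)=2\big(P(F;U)-P(E;U)\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{patch}]
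Let $X_a$ be the field on $U_a$ given by Lemma \ref{dual}, extended by zero. Put
$$X=\sum_a\zeta_a^2X_a,\qquad h=2\sum_a\zeta_a\nabla\zeta_a\cdot X_a.$$
Let $\psi\in C^1(Y)$. The functions $\max\{\zeta_a-\epsilon,0\}^2\psi$ belong to $C^1_c(U_a)$ and converge to $\zeta_a^2\psi$ in $C^1$ as $\epsilon\to0$. Hence
$$\int_YX_a\cdot\nabla(\zeta_a^2\psi)=0,\qquad\int_EX_a\cdot\nabla(\zeta_a^2\psi)=\int\zeta_a^2\psi\,d\mu_E.$$
Summing over $a$, we see that $\dv X=h$ and that $X$ is adapted to $E$.

By the first identity in \eqref{partition},
$$\sum_a\zeta_a^2|X_a-X|^2=\sum_a\zeta_a^2|X_a|^2-|X|^2\le1-|X|^2.$$
By the second identity, $h=2\sum_a\nabla\zeta_a\cdot\zeta_a(X_a-X)$. The Cauchy--Schwarz inequality and the third identity now give
$$h^2\le4\sum_a|\nabla\zeta_a|^2\,\sum_a\zeta_a^2|X_a-X|^2\le4|d\Phi|^2(1-|X|^2).\qedhere$$
\end{proof}

\begin{remark}\label{sharp}
Let $Y=S^n(\rho)$, let $\tau$ be the antipodal map, and let $\Phi(y)=y/\rho$. Then $|d\Phi|^2=n/\rho^2$. The odd sets of least perimeter are the hemispheres, by the isoperimetric inequality. According to \eqref{morgan}, their cones fail to minimize once $|d\Phi|^2>\frac{n}{n-1}\cdot\frac{n^2}4$. So the constant $1/4$ in Theorem \ref{main2} cannot be replaced by a larger one independent of $n$.
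\end{remark}

\section{Density Results}

In this section $n+1=2m$, $S^n$ is the unit sphere of $\CC^m$, and $\sigma(z)=e^{i\pi/k}z$. Let
$$\lambda_k=k(k+n-1)$$
be the eigenvalue of $-\Delta$ on spherical harmonics of degree $k$. We first show that sets which are odd for $\sigma$ have large perimeter. The argument is that of Ledoux \cite{Ledoux}.

\begin{lemma}\label{lower}
If $E\subseteq S^n$ has finite perimeter and is odd for $\sigma$, then
$$\frac{P(E)}{|S^{n-1}|}\ge\frac12\sqrt{\frac{\lambda_k}{n}}\ge\frac12\sqrt k.$$
\end{lemma}

\begin{proof}
Let $u=2\chi_E-1$, so that $u\circ\sigma=-u$. Composition with $\sigma$ multiplies a monomial $z^\alpha\bar z^\beta$ by $e^{i\pi(|\alpha|-|\beta|)/k}$. This factor is not $-1$ when $|\alpha|+|\beta|<k$. Hence $u$ is orthogonal to all polynomials of degree less than $k$. For the heat flow $u_t=e^{t\Delta}u$, it follows that
\begin{equation}\label{decay}
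\int_{S^n}u\,u_t\le e^{-\lambda_kt}|S^n|.
\end{equation}
On a closed manifold with nonnegative Ricci curvature, every bounded function $u$ satisfies $2t|\nabla u_t|^2\le e^{t\Delta}(u^2)-u_t^2$ (see \cite[Theorem 4.7.2]{BGL}). In our case this gives $|\nabla u_t|\le(2t)^{-1/2}$. Since $|Du|(S^n)=2P(E)$, we obtain
\begin{equation}\label{speed}
|S^n|-\int_{S^n}u\,u_t=-\int_0^t\!\!\int_{S^n}u\,\Delta u_s\,ds\le\int_0^t\frac{2P(E)}{\sqrt{2s}}\,ds=2\sqrt{2t}\,P(E).
\end{equation}
Take $t=1/\lambda_k$. Then \eqref{decay}, \eqref{speed} and \eqref{wallis} yield
$$\frac{P(E)}{|S^{n-1}|}\ge\frac{(1-e^{-1})\sqrt\pi}{2}\sqrt{\frac{\lambda_k}{n}}.$$
Finally, $(1-e^{-1})\sqrt\pi>1$ and $\lambda_k\ge kn$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $n+1=2m$ and $1\le k\le n/5$. The group $\ZZ_k$ generated by $\sigma^2$ acts freely on $S^n$. Let $Y=S^n/\ZZ_k$ be the lens space, so that $C(Y)=\CC^m/\ZZ_k$. The map $\sigma$ induces an isometric involution $\tau$ of $Y$. Consider
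$$\Phi(z)=z\otimes\dots\otimes z\in(\CC^m)^{\otimes k},$$
regarded as a map into a real Euclidean space. On $S^n$ we have $|\Phi|=1$ and $\Phi\circ\sigma=-\Phi$. So $\Phi$ descends to $Y$, and $\Phi\circ\tau=-\Phi$. Its real components are homogeneous harmonic polynomials of degree $k$. Therefore
$$|d\Phi|^2=-\langle\Phi,\Delta\Phi\rangle=\lambda_k\le\frac n5\cdot\frac{6n}5<\frac{n^2}4.$$
Let $E\subseteq S^n$ be the preimage of an odd set of least perimeter in $Y$. By Theorem \ref{main2}, $C(E)$ is minimizing in $\RR^{n+1}$. Put $C_k=\spt\mu_{C(E)}$. Property (1) holds because $E$ is odd for $\sigma$.

The lower bound in (2) is Lemma \ref{lower}. For the upper bound, Lemma \ref{odd} gives $P(E)\le\sqrt{\lambda_k/(2\pi)}\,|S^n|$. As $n\ge5$, we have $k/(n-1)\le1/4$. So by \eqref{wallis},
$$\Theta(C_k)\le\sqrt{\frac{\lambda_k}{n-1}}\le\sqrt{\frac{5k}4}\le\frac65\sqrt k.$$

For (3), consider a circle $\{e^{i\theta}z\}$ with $z\ne0$. If it missed $C_k$, it would lie in one component of $\CC^m\setminus C_k$, and $\sigma$ would preserve this component. But $\chi_{C(E)}$ is almost everywhere constant on each component, which contradicts oddness. So the circle meets $C_k$, and by $\sigma$-invariance it does so in at least $2k$ points. A polynomial of degree less than $k$ restricts to the circle as a trigonometric polynomial of degree at most $k-1$. Such a function has at most $2k-2$ zeros unless it vanishes identically. Hence a polynomial of degree less than $k$ which vanishes on $C_k$ vanishes on all these circles, and is zero.

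It remains to estimate $\Theta^*(n)$ for every $n\geq2$. The upper bound is \eqref{upper}. For $n\le25$, a hyperplane gives the lower bound. For $n>25$, take $k=\lfloor(n-1)/5\rfloor$, so that $k\ge(n-5)/5\ge4n/25$. If $n$ is odd, use $C_k\subseteq\RR^{n+1}$. If $n$ is even, use $C_k\times\RR$ with $C_k\subseteq\RR^n$; this product is minimizing and has the same density. In both cases $\Theta^*(n)\ge\frac12\sqrt k\ge\frac15\sqrt n$.
\end{proof}

\begin{remark}\label{range}
If a minimizing hypercone satisfies (1) in Theorem \ref{main1}, then Lemma \ref{lower} and \eqref{upper} give $\lambda_k\le16n^2$. In particular $k\le4n$.
\end{remark}

\section{Two Examples With Known Singular Sets}

\subsection{An Isolated Singularity}
The cross sections in Example \ref{ex1} are obtained by the equivariant reduction of Hsiang and Lawson \cite{HL}; see \cite{CS} for closely related minimal hypertori. Our point is that their cones are minimizing. Here Proposition \ref{tilt} plays the role of Lawlor's criterion \cite{Lawlor}.

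\begin{proof}[Proof of Example \ref{ex1}]
Let $n=3m-1$ and write points of $S^n$ as $(x_1,x_2,x_3)$ with $x_i\in\RR^m$. The map
$$\pi(x_1,x_2,x_3)=(|x_1|,|x_2|,|x_3|)=(y_1,y_2,y_3)\in S^2$$
is a Riemannian submersion over the open positive octant. Its fibers have volume proportional to $e^{(m-1)w}$, where $w=\log(y_1y_2y_3)$. The function $w$ has a critical point at $o=(1,1,1)/\sqrt3$, with Hessian $-6g_{S^2}$. Put
$$g_m=6(m-1)g_{S^2},\qquad w_m=(m-1)(w-w(o)).$$
In $g_m$-normal coordinates $\xi$ at $o$, the metrics $g_m$ converge to the Euclidean metric and $w_m\to-|\xi|^2/2$, smoothly on compact sets.

The preimage of a curve is minimal exactly when
\begin{equation}\label{curve}
\kappa+\partial_\nu w_m=0,
\end{equation}
where $\nu$ is the unit normal and $\kappa$ is its tangential divergence, both for $g_m$. The unit circle solves the limiting equation. The linearization there is $v\mapsto-v''-2v$. It is invertible from $C^{2,\alpha}(S^1)$ to $C^{\alpha}(S^1)$, since $2$ is not the square of an integer. By the implicit function theorem, for large $m$ there are closed embedded solutions $\gamma_m$ of \eqref{curve} converging smoothly to the unit circle. Let $E$ be the preimage of the small disk bounded by $\gamma_m$. Then $\partial E$ is a smooth embedded $S^1\times(S^{m-1})^3$.

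Let $d$ be the signed $g_m$-distance to $\gamma_m$, positive outside. For large $m$, it has uniformly bounded derivatives of each order on $\{|d|\le1/2\}$. The function
$$L=\Delta_{g_m}d+\langle\nabla w_m,\nabla d\rangle_{g_m}$$
vanishes on $\gamma_m$ by \eqref{curve}. Hence $|L|\le C|d|$ on this set, where constants are independent of $m$. Let $\eta(d)=\max\{1-4d^2,0\}^2$. Let $X$ be the horizontal vector field on $S^n$ of length $\eta(d)$ in the direction of increasing $d$, extended by zero. It is $C^1$ and equals the outer unit normal along $\partial E$, so it is adapted to $E$. On $\{|d|\le1/2\}$ we have
$$|\dv X|=\sqrt{6(m-1)}\,\big|\eta'(d)+\eta(d)L\big|\le C'\sqrt m\,|d|,\qquad 1-|X|^2\ge4d^2.$$
Since $n=3m-1$, the inequality \eqref{key} holds for large $m$. By Proposition \ref{tilt}, $C(E)$ is minimizing.

Finally, the principal curvature of $\partial E$ along the first factor $S^{m-1}$ is a constant nonzero multiple of $\partial_\nu\log y_1$. This function has opposite signs at the maximum and the minimum of $y_1$ on $\gamma_m$. So the principal curvatures are not constant.
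\end{proof}

\subsection{A Singular Set Which Is Not a Manifold}
Let $A_1,\dots,A_q$ be symmetric $p\times p$ matrices with $A_iA_j+A_jA_i=2\delta_{ij}I$. On $\RR^p\times\RR^q$, define
$$f(x,z)=\sum_{i=1}^qz_i\langle A_ix,x\rangle.$$
The zero set of $f$ is invariant under separate dilations of $x$ and $z$. So there are two radial directions towards which we can tilt the normal.

\begin{prop}\label{cubic}
If $p\ge8$ and $q\ge7$, then $\{f<0\}$ is minimizing in $\RR^{p+q}$.
\end{prop}

\begin{proof}
Let $S=\{x=0\}\cup\{z=0\}$. Outside $S$, put
$$W=\nabla f+f\Big(\frac x{|x|^2}+\frac z{|z|^2}\Big),\qquad Z=\frac W{|W|}.$$
We check in the Appendix that $\nabla f$ and $W$ do not vanish outside $S$, and that wherever $f\ne0$,
\begin{equation}\label{divZ}
\frac{|W|}{f}\,\dv Z\ge\frac{p-8}{|x|^2}+\frac{q-7}{|z|^2}.
\end{equation}
Along $\{f=0\}\setminus S$, the field $Z$ is the outer unit normal of $\{f<0\}$. By \eqref{divZ}, $f\dv Z\ge0$. So Lemma \ref{sub} applies.
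\end{proof}

\begin{proof}[Proof of Example \ref{ex2}]
For $z\in\OO$, the linear map $A_z(u,v)=(\bar zv,zu)$ of $\OO^2$ is symmetric, and $A_z^2=|z|^2I$. Thus Proposition \ref{cubic} applies with $p=16$, $q=8$ and $f=2\langle zu,v\rangle$. We have
$$|\nabla f|^2=4\big(|u|^2|v|^2+|v|^2|z|^2+|z|^2|u|^2\big).$$
So $\{f=0\}$ is smooth, and $f$ changes sign across it, except where two of $u,v,z$ vanish. At a point $(0,0,z_0)$ with $z_0\ne0$, the blow-up of $\{f<0\}$ is $\{\langle z_0u,v\rangle<0\}$. Its boundary is the product of $\RR^8$ and a quadratic cone of signature $(8,8)$, so the point is singular. The other two coordinate subspaces are treated in the same way. No nonzero translation preserves the union of the three subspaces. Hence the cone is not a cylinder.
\end{proof}

\section*{Appendix}

Here we verify \eqref{divZ}. Write
$$s=|x|^2,\quad t=|z|^2,\quad F_i=\langle A_ix,x\rangle,\quad\phi=|F|^2,\quad R=\frac xs+\frac zt,$$
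and $A_z=\sum_iz_iA_i$. The anticommutation relations imply that each $A_i$ is trace free and that $\langle A_zx,A_{z'}x\rangle=\langle z,z'\rangle s$. Since $\nabla f=(2A_zx,F)$ and $\nabla\phi=(4A_Fx,0)$, we obtain
$$\Delta f=0,\qquad G:=|\nabla f|^2=4st+\phi,$$
$$\nabla f\cdot\nabla s=4f,\qquad\nabla f\cdot\nabla t=2f,\qquad\nabla f\cdot\nabla\phi=8sf.$$
By homogeneity,
$$R\cdot\nabla s=R\cdot\nabla t=2,\qquad R\cdot\nabla\phi=\frac{4\phi}s,\qquad R\cdot\nabla f=f\Big(\frac2s+\frac1t\Big).$$
Also $|R|^2=\frac1s+\frac1t$ and $\dv R=\frac{p-2}s+\frac{q-2}t$. Therefore $W=\nabla f+fR$ satisfies
$$\dv W=f\Big(\frac ps+\frac{q-1}t\Big),\qquad|W|^2=G+f^2Q,\qquad Q:=\frac5s+\frac3t.$$
In particular $|W|^2\ge G\ge4st>0$ outside $S$.

Next we differentiate $G$, $f^2$ and $Q$ along $W$. We have $W\cdot\nabla s=6f$ and $W\cdot\nabla t=4f$. So where $f\ne0$,
\begin{align*}
\frac{W\cdot\nabla G}{f}&=24s+24t+\frac{4\phi}s\le6G\Big(\frac1s+\frac1t\Big),\\
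\frac{W\cdot\nabla(f^2)}{f}&=2G+2f^2\Big(\frac2s+\frac1t\Big)\le2|W|^2,\\
\frac{W\cdot\nabla Q}{f}&=-\frac{30}{s^2}-\frac{12}{t^2}\le0.
\end{align*}
Combining these three inequalities gives
$$\frac{W\cdot\nabla|W|^2}{2f|W|^2}\le\frac3s+\frac3t+Q=\frac8s+\frac6t.$$
Consequently,
$$\frac{|W|}f\dv\frac W{|W|}=\frac{\dv W}{f}-\frac{W\cdot\nabla|W|^2}{2f|W|^2}\ge\frac{p-8}s+\frac{q-7}t,$$
which is \eqref{divZ}.

\end{document}
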